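\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
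\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}

\begin{document}
\title[Andersen's conjecture and characters of the Hecke algebra]{On Andersen's conjecture and irreducible characters of the Iwahori-Hecke algebra modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen conjectured that the indecomposable tilting modules of $GL_N$ in characteristic $p$ have the same characters as their quantum analogues throughout the lowest $p^2$-alcove. The known counterexamples involve only finitely many primes for each $N$. We use vector bundles on the projective line to show that the conjecture fails for every $N\geq 4$ and every prime $p\geq N$. It cannot be repaired by lowering the exponent $2$. For each $\varepsilon>0$ we find an $N$ such that, for all large $p$, some irreducible character of the Iwahori-Hecke algebra at a $p$th root of unity, labeled by a partition with at most $N$ rows and fewer than $p^{1+\varepsilon}$ boxes, becomes reducible modulo $p$. We also show that the set of weights of $GL_6$ at which the two tilting characters differ has no piecewise linear description uniform in $p$.
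\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a nonzero element of a field. The Iwahori-Hecke algebra $H_n(q)$ of type $A$ has generators $T_1,\ldots,T_{n-1}$, which satisfy the braid relations and
\begin{equation}
(T_i-q)(T_i+1)=0 .
\end{equation}
For generic $q$ its irreducible characters are determined by the Frobenius formula of Ram \cite{Ra}. Jing and Liu \cite{JL} evaluated this formula with vertex operators and obtained closed expressions for hooks and two-row partitions.

The characters are much harder to find when the algebra is not semisimple. Let $p$ be a prime and $\zeta$ a primitive complex $p$th root of unity. The irreducible characters of $H_n(\zeta)$ are known through the work of Lascoux, Leclerc and Thibon \cite{LLT} and Ariki \cite{Ar}. Reduction modulo $p$ sends $\zeta$ to $1$ and turns them into modular characters of the symmetric group $\mathfrak S_n$, whose irreducible modular characters are unknown. So one wants to know when the reductions stay irreducible. James \cite{Ja} conjectured that they do for $n<p^2$. For partitions with at most $N$ rows, Schur-Weyl duality turns the question into a comparison of the tilting module $T(\la)$ of $GL_N$ in characteristic $p$ with the tilting module $T_\zeta(\la)$ of the quantum group, whose character was found by Soergel \cite{So}. Andersen \cite{An} conjectured that for $p\geq N$
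\begin{equation}\label{e:andersen}
\ch T(\la)=\ch T_\zeta(\la)\qquad\text{if}\quad h(\la):=\la_1-\la_N+N-1<p^2 .
\end{equation}

Williamson \cite{Wi} showed that both conjectures fail for certain primes that grow exponentially with $N$ (see also \cite{Sp} for a small counterexample to James's conjecture for Hecke algebras). His examples come from the finite flag variety, which produces only finitely many bad primes for each $N$. They leave open whether \eqref{e:andersen} holds when $N$ is fixed and $p$ is large. The analogous statement for Lusztig's conjecture is a theorem \cite{AJS}. The difficulty with \eqref{e:andersen} is that the number of alcoves in its range grows with $p$, so it does not follow from the formula for $\ch T(\la)$ in terms of $p$-Kazhdan-Lusztig polynomials \cite{RW,AMRW}. It is also the first step in the picture of Lusztig and Williamson \cite{LW}, in which tilting characters for large $p$ arise in generations governed by the powers of $p$. To our knowledge the question has remained open.

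In this paper we answer it in the negative. First, we give an explicit weight that violates \eqref{e:andersen} for every $N\geq4$ and every prime $p\geq N$ (Theorem \ref{t:four}). Next, we show that for $GL_6$ the two characters differ along the modular hyperbola $mm'\equiv1\pmod p$ (Theorem \ref{t:six}). Hence six rows suffice to contradict James's conjecture for every $p>100$, and the weights at which the characters differ obey no piecewise linear rule uniform in $p$. Our main result is Theorem \ref{t:main}: for every $\varepsilon>0$ there is a rank $N$, independent of $p$, in which the characters differ for all large $p$ at a weight with $h(\la)<p^{1+\varepsilon}$. The exponent is best possible, because in a fixed rank they agree for $h(\la)\leq Cp$ once $p$ is large in terms of $C$.

The method is to compute on the stack of vector bundles on $\PP^1$. Tilting characters count composition factors of perverse sheaves on this stack. This follows from the Finkelberg-Mirkovi\'c conjecture \cite{FM}, proved by Bezrukavnikov and Riche \cite{BR}, and a version of Yun's geometric Ringel duality \cite{Yu}. As in \cite{JMW,Wi}, an extra composition factor is detected by a self-intersection number divisible by $p$. The new point is that spaces of subsheaves in the style of Laumon \cite{La} give such numbers as polynomials in the degrees of the bundle, and that the nonlinear factors of these polynomials vanish modulo $p$ at very small arguments. The method does not identify the extra constituents, and we make no claim for $N\leq3$.

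Section 2 relates tilting characters to vector bundles and proves a criterion for the two characters to differ. In Section 3 we construct the maps needed for the criterion and compute their Euler numbers. Section 4 treats four and six rows, and Section 5 proves the main result with the help of Helfgott's growth theorem.

\section{Tilting characters and vector bundles on the projective line}

A \emph{dominant weight} of $GL_N$ is a weakly decreasing $\la\in\ZZ^N$, and $s_\la$ denotes its Weyl character. We call $\la$ \emph{exceptional} for $GL_N$ if $\ch T(\la)\neq\ch T_\zeta(\la)$. This property is unchanged when we add a multiple of $(1,\ldots,1)$ to $\la$ or replace $\la$ by $(-\la_N,\ldots,-\la_1)$.

Let $S^\kappa$ and $D^\la$ be the Specht modules and the simple modules of $\mathfrak S_n$ in characteristic $p$, where $\la$ is $p$-regular. Let $S^\kappa_\zeta$ and $D^\la_\zeta$ be those of $H_n(\zeta)$. If $a_{\nu\la}$ is the multiplicity of $D^\la$ in a reduction of $D^\nu_\zeta$ modulo $p$, then $a_{\nu\nu}=1$ and
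\begin{equation}\label{e:adjust}
[S^\kappa:D^\la]=\sum_\nu[S^\kappa_\zeta:D^\nu_\zeta]\,a_{\nu\la}.
\end{equation}

\begin{prop}[{\cite{Er}, \cite[Chapter 4]{Do}}]\label{p:SW}
For a $p$-regular partition $\la\vdash n$ with at most $N$ rows,
\[
\ch T(\la)=\sum_\kappa[S^\kappa:D^\la]\,s_\kappa,\qquad
\ch T_\zeta(\la)=\sum_\kappa[S^\kappa_\zeta:D^\la_\zeta]\,s_\kappa,
\]
where $\kappa$ runs over the partitions of $n$ with at most $N$ rows.
\end{prop}

\begin{cor}\label{c:reducible}
Suppose that such a partition $\la$ is exceptional for $GL_N$. Then it is exceptional for $GL_{N'}$ for all $N'\geq N$, and some $D^\nu_\zeta$, where $\nu\vdash n$ has at most $N$ rows, is reducible modulo $p$.
\end{cor}
\begin{proof}
There is a $\kappa$ with at most $N$ rows such that $[S^\kappa:D^\la]\neq[S^\kappa_\zeta:D^\la_\zeta]$. This gives the first assertion. By \eqref{e:adjust} there is a $\nu\neq\la$ with $[S^\kappa_\zeta:D^\nu_\zeta]a_{\nu\la}\neq0$. It dominates $\kappa$, so it has at most $N$ rows. The reduction of $D^\nu_\zeta$ contains both $D^\nu$ and $D^\la$.
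\end{proof}

For the rest of this section let $p>N$. Varieties and stacks are defined over an algebraic closure $\FF$ of a finite field of characteristic different from $p$. We use \'etale sheaves with coefficients in $\Bbbk$, which is either $\Fp$ or $\Qp$.

Let $\Gr$ be the affine Grassmannian of lattices in $\FF((t))^N$. For $y\in\ZZ^N$ put $L_y=\bigoplus_it^{-y_i}\FF[[t]]$. Let $I\subset GL_N(\FF[[t]])$ consist of the matrices that are upper unitriangular at $t=0$, and let $I^-\subset GL_N(\FF[t^{-1}])$ consist of those that are lower triangular at $t=\infty$. Their orbits are $\Gr_y=IL_y$ and $\Gr^y=I^-L_y$. The first is an affine space. We denote its dimension by $\ell(y)$ and its inclusion by $i_y$.

For $x\in\ZZ^N$ let $\cT_x$ be the indecomposable tilting perverse sheaf with support $\overline{\Gr_x}$ (see \cite{BBM}). It is $I$-equivariant. The complexes $i_y^*\cT_x$ and $i_y^!\cT_x$ are constant, are concentrated in degree $-\ell(y)$, and have the same rank $\tau_{yx}(\Bbbk)$, with $\tau_{xx}(\Bbbk)=1$. Moreover
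\begin{equation}\label{e:zero}
\text{the natural map } i_y^!\cT_x\longrightarrow i_y^*\cT_x\text{ is zero for }y\neq x .
\end{equation}
Otherwise the tilting property would give maps $\cT_y\to\cT_x\to\cT_y$ whose composite is nonzero on $\Gr_y$, and $\cT_y$ would be a summand of $\cT_x$.

Put $\rho=(N-1,\ldots,1,0)$. The $I$-orbits are matched in the usual way with the dominant weights in $\mathfrak S_N\rho-\rho+p\ZZ^N$, and we write this bijection as $y\mapsto\la(y)$. For dominant $\mu$ it takes the rearrangements $y$ of $\mu$ to the dominant weights of the form $p\mu+w\rho-\rho$, in such a way that $\ell(y)$ is $\sum_{i<j}(\mu_i-\mu_j)$ minus the number of inversions of $w$. Let $x(\mu)$ be the unique rearrangement for which $\ell$ is least. Then $\la^\mu:=\la(x(\mu))$ has entries
\begin{equation}\label{e:weight}
\la^\mu_i=p\mu_i+\#\{j\mid\mu_j>\mu_i\}-\#\{j\mid\mu_j<\mu_i\}.
\end{equation}

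\begin{prop}[\cite{BR,ABG}]\label{p:FM}
For $p>N$ and $x\in\ZZ^N$,
\[
\ch T(\la(x))=\sum_y\tau_{yx}(\Fp)\,s_{\la(y)},\qquad
\ch T_\zeta(\la(x))=\sum_y\tau_{yx}(\Qp)\,s_{\la(y)} .
\]
\end{prop}

The first formula comes from the equivalence of highest weight categories between $I$-equivariant perverse sheaves on $\Gr$ and the extended principal block, conjectured in \cite{FM} and proved in \cite{BR}. The second comes from the quantum version of that equivalence \cite{ABG}, or from \cite{So} and \cite{Yu}. The opposite sign convention for $L_y$ replaces all weights by their duals, which does not affect our results.

Let $\Bun$ be the smooth stack of vector bundles of rank $N$ on $\PP^1$. Its points are the bundles $\cO(\mu)=\bigoplus_i\cO(\mu_i)$ with $\mu$ dominant. The bundles $\cO(\nu)$ with $\nu\leq\mu$ in the dominance order form an open substack $U_\mu$ of finite type, whose only closed point is $\cO(\mu)$. We shift the perverse $t$-structure on smooth stacks so that the constant sheaf is perverse. Let $\delta_\mu$ be the simple perverse sheaf on $U_\mu$ supported at the closed point.

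The next result is a form of the Ringel duality of \cite{Yu}. We include a proof because we need modular coefficients.

\begin{thm}\label{t:duality}
Let $x=x(\mu)$. For every perverse sheaf $M$ on $U_\mu$,
\begin{equation}\label{e:mult}
[M:\delta_\mu]=\sum_y(-1)^{\ell(y)}\,\tau_{yx}(\Bbbk)\,\chi(M_{\cO(y)}),
\end{equation}
where $\chi(M_{\cO(y)})$ is the Euler characteristic of the stalk at $\cO(y)$.
\end{thm}
\begin{proof}
Let $\widetilde U$ be the stack of bundles in $U_\mu$ with a complete flag in the fiber at $\infty$. Its points are indexed by the $y$ whose decreasing rearrangement is at most $\mu$. The point $y$ has codimension $\ell(y)$ and a connected automorphism group. Let $j_y$ be its inclusion, put
\[
\Delta^y=j_{y!}\Bbbk[-\ell(y)],\qquad\nabla^y=j_{y*}\Bbbk[-\ell(y)],
\]
and let $\mathrm{IC}^y$ be the corresponding simple perverse sheaf. Pullback from $U_\mu$ to $\widetilde U$ is exact, takes distinct simple objects to distinct simple objects, and takes $\delta_\mu$ to $\mathrm{IC}^x$. So it suffices to prove the analogous formula for $[M:\mathrm{IC}^x]$ on $\widetilde U$.

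Let $X$ be the closure of $GL_N(\FF[[t]])L_\mu$, a projective variety containing the support of $\cT_x$. Gluing a lattice to the trivial bundle on $\PP^1\setminus\{0\}$ defines $\beta:X\to\widetilde U$, and the preimage of $y$ is $X^y=X\cap\Gr^y$. Define
\[
\Phi(M)=R\Gamma(X,\cT_x\otimes\beta^*M).
\]
We claim that
\begin{equation}\label{e:Phi}
\Phi(\Delta^y)=R\Gamma_c(X^y,\cT_x)[-\ell(y)],\qquad
\Phi(\nabla^y)=R\Gamma(X^y,\cT_x)[-\ell(y)].
\end{equation}
The first formula is base change. For the second, let $I'$ be a finite-dimensional quotient through which $I$ acts on $X$. The map
\[
I'\times X\longrightarrow X\times\widetilde U,\qquad(g,L)\longmapsto(L,\beta(gL))
\]
is smooth, because $\mathrm{Lie}\,I+\mathrm{Lie}\,I^-=\mathfrak{gl}_N((t))$. Consider the natural map from $\cT_x\otimes\beta^*j_{y*}\Bbbk$ to the direct image of $\cT_x|_{X^y}$, and pull it back along the action map $I'\times X\to X$. By equivariance and smooth base change it becomes the pullback of the K\"unneth isomorphism $\cT_x\boxtimes j_{y*}\Bbbk\to(\mathrm{id}\times j_y)_*(\cT_x\boxtimes\Bbbk)$. This proves \eqref{e:Phi}.

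The variety $X^y$ is a transversal slice to $\Gr_y$: a neighborhood of $\Gr_y$ in $X$ is isomorphic to $\Gr_y\times X^y$, compatibly with the $I$-orbits. A one-parameter group preserving these orbits contracts $X^y$ to $L_y$ (cf. \cite{KL}). By the contraction principle, $\Phi(\Delta^y)\to\Phi(\nabla^y)$ is therefore the stalk at $L_y$ of the map $i_y^!\cT_x[-\ell(y)]\to i_y^*\cT_x[-\ell(y)]$. Both complexes lie in degree $0$ and have dimension $\tau_{yx}(\Bbbk)$.

The two halves of the perverse $t$-structure are generated under extensions by the $\Delta^y[i]$ and by the $\nabla^y[-i]$ with $i\geq0$. Hence $\Phi$ is $t$-exact, and $\Phi(\mathrm{IC}^y)$ is the image of $\Phi(\Delta^y)\to\Phi(\nabla^y)$. By \eqref{e:zero} this is $0$ for $y\neq x$, and it is $\Bbbk$ for $y=x$. Thus $[M:\mathrm{IC}^x]=\dim\Phi(M)$. The formula follows, since $[M]=\sum_y(-1)^{\ell(y)}\chi(M_y)[\Delta^y]$ in the Grothendieck group.
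\end{proof}

Let $\pi:Z\to U_\mu$ be a proper representable morphism from a smooth stack. Put $\cE=\cO(\mu)$ and let $F$ be the scheme-theoretic fiber over $\cE$. For $\xi\in F$ let $\cN_\xi\subset\Ext^1(\cE,\cE)$ be the space of first-order deformations of $\cE$ that lift to deformations of $\xi$. We say that $\pi$ is \emph{admissible} if, for some $f$,
\begin{itemize}
\item[(a)] $F$ is smooth and irreducible of dimension $f$;
\item[(b)] $\dim\cN_\xi=f$ for all $\xi\in F$;
\item[(c)] the variety $\{(\xi,\xi',v)\mid\xi,\xi'\in F,\ v\in\cN_\xi\cap\cN_{\xi'}\}$ has dimension at most $2f$.
\end{itemize}
The spaces $\cN_\xi$ then form a vector bundle $\cN$ on $F$. We call $E(\pi)=\int_Fc_f(\cN^*)$ the \emph{Euler number} of $\pi$.

\begin{thm}\label{t:criterion}
Let $\pi:Z\to U_\mu$ be admissible. If $p>N$ and $p$ divides $E(\pi)$, then $\la^\mu$ is exceptional for $GL_N$.
\end{thm}
\begin{proof}
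Choose a transversal slice at $\cE$. This is a smooth variety $Y$ with a smooth map to $U_\mu$ and a single point $0$ over $\cE$, such that $T_0Y=\Ext^1(\cE,\cE)$. Every neighborhood of $0$ maps onto $U_\mu$. Put $Z_Y=Z\times_{U_\mu}Y$ and $W=Z_Y\times_YZ_Y$. Since $\pi$ is proper, we may shrink $Y$ so that all components of $Z_Y$ and of $W$ meet the fiber over $0$.

By (a) and (b), $Z_Y$ is smooth of dimension $2f$ and $\cN$ is the normal bundle of $F$ in it. The normal cone of $F\times F$ in $W$ has the same dimension as $W$. It lies in $\cN\times\cN$, inside the locus where the two vectors have the same image in $T_0Y$. By (c) we get $\dim W\leq2f$. So $\pi$ is semismall onto its image, and a shift $M(\Bbbk)$ of $\pi_*\Bbbk$ is perverse.

The multiplicity $[M(\Bbbk):\delta_\mu]$ can be computed on $Y$, where $\delta_\mu$ becomes the skyscraper sheaf $\delta$ at $0$. There $\Hom(\delta,M(\Bbbk))$ and $\Hom(M(\Bbbk),\delta)$ are both identified with the top homology of $F$, which is one-dimensional. The composition pairing between them is the self-intersection number $(-1)^fE(\pi)$ of $F$; see \cite[Section 3]{JMW}.

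The decomposition theorem \cite{BBD} shows that $M(\Qp)$ is semisimple, so $[M(\Qp):\delta_\mu]=1$. Over $\Fp$ we have a monomorphism $\delta\to M(\Fp)$ and an epimorphism $M(\Fp)\to\delta$ with zero composite, so $[M(\Fp):\delta_\mu]\geq2$. The Euler characteristics of the stalks are the same for the two fields. By \eqref{e:mult}, $\tau_{yx}(\Fp)\neq\tau_{yx}(\Qp)$ for $x=x(\mu)$ and some $y$. Now apply Proposition \ref{p:FM}.
\end{proof}

\section{Admissible maps and their Euler numbers}

A \emph{link of length $d$} is a bundle which, after twisting by a line bundle, has the form $\cA\oplus\cB$, where $\cA=\cO(g)^a$ and $\cB$ is a sum of copies of $\cO$ and $\cO(1)$, each of degree at most $g-2d-1$. Its first-order deformations form the space $\Ext^1(\cA,\cB)$. We write $\Quot_d(\cA)$ for the scheme of torsion quotients of $\cA$ of length $d$. It is smooth and irreducible of dimension $ad$.

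To a link we attach the stack of pairs consisting of a bundle, of the same rank and degree as $\cA\oplus\cB$, and a subsheaf $\cK$ of rank $a$ and degree $\deg\cA-d$. This is one of Laumon's stacks \cite{La}. It is smooth because $\Ext^2$ vanishes on a curve, and it is a relative Quot scheme over $\Bun$, hence proper.

\begin{lem}\label{l:link}
The fiber of this stack over $\cA\oplus\cB$ is $\Quot_d(\cA)$. The first-order deformations that lift at a quotient $\cC=\cA/\cK$ form the subspace
\[
\Ext^1(\cC,\cB)=H^0(\cC\otimes\cB^*\otimes\cO(-2))^*\ \subset\ \Ext^1(\cA,\cB).
\]
\end{lem}
\begin{proof}
A subsheaf of rank $a$ with nonzero projection to $\cB$ has degree at most $\deg\cA-2d-1$. Hence $\cK\subset\cA$. The summands of $\cK$ have degree at least $g-d$, so $\Hom(\cK,\cB)=0$. The tangent space $\Hom(\cK,\cC\oplus\cB)$ of the fiber is therefore that of $\Quot_d(\cA)$, and the two schemes coincide. A deformation lifts if and only if its image in $\Ext^1(\cK,\cC\oplus\cB)=\Ext^1(\cK,\cB)$ vanishes. The kernel of $\Ext^1(\cA,\cB)\to\Ext^1(\cK,\cB)$ is $\Ext^1(\cC,\cB)$, and the displayed equality is Serre duality.
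\end{proof}

\begin{lem}\label{l:meet}
Let $\cC$ and $\cC'$ be torsion quotients of length $d$ of $\cV=\cO(g)^r$, and let $\cC''$ be their largest common quotient. If $\cL$ is a line bundle of degree at most $g-2d-1$, then
\[
\Ext^1(\cC,\cL)\cap\Ext^1(\cC',\cL)=\Ext^1(\cC'',\cL)\quad\text{in }\Ext^1(\cV,\cL).
\]
\end{lem}
\begin{proof}
Let $\cK,\cK'$ be the kernels, so that $\cC''=\cV/(\cK+\cK')$. The three spaces are the kernels of restriction to $\cK$, $\cK'$ and $\cK+\cK'$. The summands of $\cK\cap\cK'$ have degree at least $g-2d$, so $\Hom(\cK\cap\cK',\cL)=0$. Thus $\Ext^1(\cK+\cK',\cL)$ embeds in $\Ext^1(\cK,\cL)\oplus\Ext^1(\cK',\cL)$.
\end{proof}

\begin{prop}\label{p:four}
For $g\geq4$ and $\mu=(g,g,1,0)$ there is an admissible map to $U_\mu$ with Euler number $2g-5$.
\end{prop}
\begin{proof}
Regard $\cO(\mu)$ as a link of length $1$. By Lemma \ref{l:link}, $F=\PP^1\times\PP^1$ and $\cN^*=\cO(1,g-3)\oplus\cO(1,g-2)$. By Lemma \ref{l:meet}, $\cN_\xi\cap\cN_{\xi'}=0$ for $\xi\neq\xi'$. So the map is admissible, with Euler number $(g-3)+(g-2)$.
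\end{proof}

\begin{exmp}
In the same way the link $\cO(g)\oplus\cO$ of length $1$ has Euler number $g-2$. For $g=p+2$, Theorem \ref{t:criterion} says that the weight $p^2+2p-2$ of $SL_2$ is exceptional. This agrees with the known characters for $SL_2$: the module $T(p^2+2p-2)$ has four Weyl factors, while its quantum analogue has two.
\end{exmp}

Nonlinear Euler numbers come from chains of links of length $2$. Let $k\geq0$ and let $\mathbf m=(m_0,\ldots,m_{k+1})$ be integers with $m_j\geq3$. Put $g_j=\sum_{i>j}(m_i+3)$ for $-1\leq j\leq k$, and define a dominant weight of rank $N=6k+6$ by
\begin{equation}\label{e:mu}
\mu(\mathbf m)=\bigl(g_{-1},\ g_0^{\,4},\ (g_1+1)^2,\ g_1^{\,4},\ \ldots,\ (g_k+1)^2,\ g_k^{\,4},\ 0\bigr),
\end{equation}
where exponents denote multiplicities. We will cut $\mu=\mu(\mathbf m)$ in the middle of each group of four equal entries.

Consider a bundle in $U_\mu$ with a flag of subsheaves $\cG_0\subset\cdots\subset\cG_k$, where $\cG_j$ has rank $6j+3$ and degree $\mu_1+\cdots+\mu_{6j+3}$. No subsheaf of that rank in such a bundle has larger degree. So the $\cG_j$ are subbundles, and the successive quotients $\cE_0,\ldots,\cE_{k+1}$ are vector bundles.

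Suppose the bundle is $\cO(\mu)$, and write its summand $\cO(g_j)^4$ as $V_j\otimes\cO(g_j)$. Then $\cG_j$ is the sum of all summands of degree greater than $g_j$ and of $P_j\otimes\cO(g_j)$, for a plane $P_j\subset V_j$. With $Q_j=V_j/P_j$ we have $\Hom(\cG_j,\cO(\mu)/\cG_j)=\Hom(P_j,Q_j)$. So the scheme of these flags is the product of $k+1$ Grassmannians $G(2,4)$, and
\begin{align*}
\cE_0&=\cO(g_{-1})\ \oplus\ P_0\otimes\cO(g_0),\\
\cE_j&=Q_{j-1}\otimes\cO(g_{j-1})\ \oplus\ \bigl(\cO(g_j+1)^2\oplus P_j\otimes\cO(g_j)\bigr)\qquad(1\leq j\leq k),\\
\cE_{k+1}^*&=\cO\ \oplus\ Q_k^*\otimes\cO(-g_k).
\end{align*}
Each of these is a link $\cA_j\oplus\cB_j$ of length $2$, because $m_j\geq3$.

Let $Z(\mathbf m)$ be the stack of bundles in $U_\mu$ with a flag as above, together with a subsheaf in each of $\cE_0,\ldots,\cE_k,\cE_{k+1}^*$ of the rank and degree prescribed by the corresponding link. Let $\pi_{\mathbf m}:Z(\mathbf m)\to U_\mu$ be the projection.

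\begin{prop}\label{p:admissible}
The map $\pi_{\mathbf m}$ is admissible.
\end{prop}
\begin{proof}
The map is a tower of relative Quot schemes, so it is proper. Passing from a flag of subbundles to its successive quotients is a smooth morphism, and Laumon's stacks are smooth. Hence $Z(\mathbf m)$ is smooth.

By Lemma \ref{l:link}, $F$ is a fiber bundle over $G(2,4)^{k+1}$ with fiber $\prod_j\Quot_2(\cA_j)$. It is smooth and irreducible of dimension $f=4(k+1)+2+4k+2=8k+8$. Since $\Ext^1(\cE_j,\cE_i)=0$ for $i<j$, the first-order deformations of the flagged bundle form the summand $\bigoplus_j\Ext^1(\cE_j,\cE_j)$ of $\Ext^1(\cO(\mu),\cO(\mu))$. So at a point $\xi$ given by planes $P_j$ and quotients $\cC_j$ we have
\begin{equation}\label{e:normal}
\cN_\xi=\bigoplus_{j=0}^{k+1}\Ext^1(\cC_j,\cB_j).
\end{equation}
This has dimension $4+8k+4=f$, which proves (a) and (b).

For $1\leq j\leq k$ the $j$th term of \eqref{e:normal} lies in
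\[
\Ext^1\bigl(V_{j-1}\otimes\cO(g_{j-1}),\ \cO(g_j+1)^2\oplus V_j\otimes\cO(g_j)\bigr),
\]
and similarly at the two ends. These spaces are independent summands of $\Ext^1(\cO(\mu),\cO(\mu))$ that do not depend on $\xi$. So $\cN_\xi\cap\cN_{\xi'}$ can be computed term by term.

Stratify the pairs $(\xi,\xi')$ by the numbers $c_j=\dim(P_j\cap P_j')$ and by the lengths $l_j\leq2$ of the largest common quotients of $\cC_j$ and $\cC_j'$. The condition on $(P_j,P_j')$ has codimension $c_j^2$, and $V_j/(P_j+P_j')$ also has dimension $c_j$.

Let $1\leq j\leq k$. The common quotient is a quotient of $V_{j-1}/(P_{j-1}+P_{j-1}')\otimes\cO(g_{j-1})$, so it depends on $l_jc_{j-1}$ parameters. Once it is chosen, each of $\cC_j$ and $\cC'_j$ depends on $2(2-l_j)$ parameters. So the condition on $(\cC_j,\cC_j')$ has codimension at least $l_j(4-c_{j-1})$. By Lemma \ref{l:meet} the $j$th term of $\cN_\xi\cap\cN_{\xi'}$ has dimension $l_j(2+c_j)$. This exceeds the codimension by at most
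\[
l_j(c_{j-1}+c_j-2)\leq\tfrac12(c_{j-1}^2+c_j^2).
\]
For $j=0$ the codimension is $l_0$ and the dimension is $l_0c_0$, so the excess is $l_0(c_0-1)\leq\frac12c_0^2$. Dually, the excess for $j=k+1$ is at most $\frac12c_k^2$. The total excess is at most $\sum_jc_j^2$. Therefore $\dim(\cN_\xi\cap\cN_{\xi'})$ is at most the codimension of the stratum in $F\times F$, which is (c).
\end{proof}

To find the Euler number we integrate over one link at a time. For a Laurent series $\varphi$ in $z^{-1}$ let $\varphi_i$ be the coefficient of $z^i$.

\begin{lem}\label{l:integral}
Let $Q$ be a vector bundle with Chern roots $x_i$ on a smooth projective variety $B$. Let $\mathcal W$ be a direct sum of bundles on $B\times\PP^1$, each an exterior product of a bundle on $B$ and a line bundle on $\PP^1$. Write its Chern roots as $w_b+n_bu$, where $u$ is the class of a point of $\PP^1$. Put
\[
\varphi(z)=\frac{\prod_b(z+w_b)}{\prod_i(z-x_i)},\qquad\psi(z)=\varphi(z)\sum_b\frac{n_b}{z+w_b}.
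\]
On the relative scheme $\Quot_2(Q\boxtimes\cO)$ over $B$, take the top Chern class of the bundle with fibers $H^0(\cC\otimes\mathcal W)$, and let $\Xi$ be its direct image on $B$. Then
\begin{equation}\label{e:Xi}
2\,\Xi=(\psi_{-1})^2-(\varphi\psi)_{-1}+2\sum_{i\geq1}i\,\varphi_i\varphi_{-i}.
\end{equation}
\end{lem}
\begin{proof}
The space of chains $\cK_2\subset\cK_1\subset Q\boxtimes\cO$ with quotients of length one maps to $\Quot_2$ with degree $2$. It is built in two steps. In each we choose a point of $\PP^1$, with point class $u_i$, and a quotient line $\cL_i$, with first Chern class $z_i$, of the fiber of the preceding bundle at that point. The top Chern class pulls back to $\prod_{i=1,2}\prod_b(z_i+w_b+n_bu_i)$.

Integrating over the quotient lines of a bundle means dividing by the product of $z-x$ over its Chern roots $x$ and taking the coefficient of $z^{-1}$. The class of $\cK_1$ is $Q-\cL_1+\cL_1(-D)$, where the diagonal $D\subset\PP^1\times\PP^1$ has class $u_1+u_2$. So $2\,\Xi$ is the coefficient of $u_1u_2z_1^{-1}z_2^{-1}$ in
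\[
\bigl(\varphi(z_1)+u_1\psi(z_1)\bigr)\bigl(\varphi(z_2)+u_2\psi(z_2)\bigr)\frac{z_2-z_1}{z_2-z_1+u_1+u_2},
\]
expanded in powers of $z_1/z_2$. The coefficient of $u_1u_2$ is
\[
\psi(z_1)\psi(z_2)-\frac{\psi(z_1)\varphi(z_2)+\varphi(z_1)\psi(z_2)}{z_2-z_1}+\frac{2\varphi(z_1)\varphi(z_2)}{(z_2-z_1)^2},
\]
and these three terms give the three terms of \eqref{e:Xi}.
\end{proof}

Define
\begin{equation}\label{e:R}
R(m)=\begin{pmatrix}9m+3&9m-3\\9m-3&25m-13\end{pmatrix}.
\end{equation}

\begin{thm}\label{t:euler}
The Euler number of $\pi_{\mathbf m}$ is
\begin{equation}\label{e:euler}
E(\pi_{\mathbf m})=\frac{m_0\cdots m_{k+1}}{2^{k+2}}\,\begin{pmatrix}m_0+1&m_0-1\end{pmatrix}R(m_1)\cdots R(m_k)\begin{pmatrix}m_{k+1}-1\\m_{k+1}+1\end{pmatrix}.
\end{equation}
\end{thm}
\begin{proof}
By \eqref{e:normal} and Lemma \ref{l:link}, $E(\pi_{\mathbf m})$ is the integral of $\Xi_0\cdots\Xi_{k+1}$ over $G(2,4)^{k+1}$, where $\Xi_j$ is the class that Lemma \ref{l:integral} attaches to the $j$th link. The Chern roots coming from $P_j^*$, or from $Q_k$ if $j=k+1$, have $n_b=m_j+1$. The two coming from $\cO(g_j+1)^2$ have $w_b=0$ and $n_b=m_j$.

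On $G(2,4)$ the classes $\sigma=c_2(Q)$ and $\sigma'=c_2(P^*)$ form an orthonormal basis of the middle cohomology, and $c_1(P^*)^2=c_1(Q)^2=\sigma+\sigma'$.

For $j=0$ write $m=m_0$ and $e_i=c_i(P_0^*)$. Then $\varphi=z+e_1+e_2z^{-1}$ and $\psi=(m+1)(2+e_1z^{-1})$, so
\begin{align*}
2\,\Xi_0&=(m+1)^2e_1^2-(m+1)(e_1^2+2e_2)+2e_2\\
&=m\bigl((m+1)\sigma+(m-1)\sigma'\bigr).
\end{align*}
For $j=k+1$ the bundle $Q_k$ replaces $P_0^*$, which exchanges $\sigma$ and $\sigma'$.

For $1\leq j\leq k$ write $m=m_j$ and $e_i=c_i(P_j^*)$. Let $h_i$ be the complete symmetric functions of the Chern roots of $Q_{j-1}$, so that $h_1^2=\sigma+\sigma'$ and $h_2=\sigma'$. Then
\begin{align*}
\varphi&=(z^2+e_1z+e_2)\sum_{i\geq0}h_iz^{-i},\\
\psi&=\bigl((4m+2)z+(3m+1)e_1+2m\,e_2z^{-1}\bigr)\sum_{i\geq0}h_iz^{-i}.
\end{align*}
The class $\Xi_0$ has degree $2$, the class $\Xi_j$ has degree $4$, and each Grassmannian has dimension $4$. So, going from left to right, only the component of $\Xi_j$ of degree $2$ on each of its two Grassmannians contributes. These components of the three terms in \eqref{e:Xi} are
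\begin{gather*}
(3m+1)^2h_1^2e_1^2+8m(2m+1)h_2e_2,\\
-(3m+1)(h_1^2+2h_2)(e_1^2+2e_2),\\
2h_1^2e_2+2h_2e_1^2+4h_2e_2 .
\end{gather*}
Their sum is
\[
m\bigl((9m+3)h_1^2e_1^2-6h_1^2e_2-6h_2e_1^2+(16m-4)h_2e_2\bigr),
\]
whose matrix in the bases $(\sigma,\sigma')$ is $mR(m)$. Integration over the Grassmannians multiplies these vectors and matrices, which gives \eqref{e:euler}.
\end{proof}

\begin{exmp}\label{x:six}
For $k=0$ and $\mathbf m=(m,m')$,
\[
E(\pi_{\mathbf m})=\binom{m+1}2\binom{m'}2+\binom m2\binom{m'+1}2=\binom{mm'}2 .
\]
This is a classical count. The class $\Xi_0$ is that of the surface of secant lines of a rational space curve of degree $m+1$, and $\Xi_1$ is the analogous class for a curve in the dual space.
\end{exmp}

\section{Applications to four-row and six-row partitions}

\begin{thm}\label{t:four}
Let $N\geq4$ and let $p\geq N$ be a prime. The partition
\[
\la=\Bigl(\frac{p^2+5p}2-5,\ \frac{p^2+5p}2-5,\ p-2\Bigr)
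\]
is exceptional for $GL_N$ and satisfies $h(\la)<p^2$. Thus Andersen's conjecture \eqref{e:andersen} fails for all these $N$ and $p$.
\end{thm}
\begin{proof}
We have $p\geq5$. Put $g=(p+5)/2$ and $\mu=(g,g,1,0)$. The Euler number in Proposition \ref{p:four} is $p$. By Theorem \ref{t:criterion} and \eqref{e:weight}, the weight $(pg-2,pg-2,p+1,3)$ is exceptional for $GL_4$. Subtracting $(3,3,3,3)$ gives $\la$, which is exceptional for $GL_N$ by Corollary \ref{c:reducible}. Finally $h(\la)\leq p(p+7)/2-6<p^2$, since $(p-3)(p-4)>0$.
\end{proof}

\begin{exmp}
For $p=5$ the modules $T(20,20,3,0)$ and $T_\zeta(20,20,3,0)$ of rank $4$ have different characters, although $h(\la)=23<25$.
\end{exmp}

\begin{rem}
Achar, Hardesty and Riche \cite{AHR} proposed a relation between the tilting modules in a cell and the tilting modules for the reductive centralizer of the corresponding nilpotent element. Theorem \ref{t:four} fits this picture for the Jordan type $(2,2)$, with $2g-5$ playing the role of a highest weight for $SL_2$. We have not used this interpretation.
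\end{rem}

The weight in Theorem \ref{t:four} has $h(\la)$ close to $p^2/2$. One might still hope for \eqref{e:andersen} in a range $h(\la)<cp^2$. This already fails for six rows.

\begin{thm}\label{t:six}
Let $p\geq7$, and let $m,m'\geq3$ be integers with $mm'\equiv1\pmod p$. Then the partition
\[
\la=\bigl(p(m+m'+6)-10,\ (p(m'+3)-5)^4\bigr)
\]
of $n=p(m+5m'+18)-30$ is exceptional for $GL_6$.
\end{thm}
\begin{proof}
By Example \ref{x:six}, $p$ divides $E(\pi_{(m,m')})$. Apply Proposition \ref{p:admissible} and Theorem \ref{t:criterion} to $\mu=(m+m'+6,(m'+3)^4,0)$. By \eqref{e:weight} we have $\la^\mu=p\mu+(-5,0,0,0,0,5)$, and we subtract $5$ from each entry.
\end{proof}

\begin{cor}
For every prime $p>100$ there are $n<p^2$ and $\nu\vdash n$ with at most six rows such that $D^\nu_\zeta$ is reducible modulo $p$.
\end{cor}
\begin{proof}
Take $m'=3$, and let $m$ be whichever of $(p+1)/3$ and $(2p+1)/3$ is an integer. Then $m+33\leq p$, so $n<p^2$. Apply Corollary \ref{c:reducible}.
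\end{proof}

\begin{exmp}
Some smaller primes work as well. For $p=53$, $m=18$ and $m'=3$ we get $\la=(1421,313^4)$ and $n=2673<53^2$.
\end{exmp}

Let $b_N(p)$ be the least value of $\ell(x)$ over the $x\in\ZZ^N$ for which $\la(x)$ is exceptional. Up to multiples of $(1,\ldots,1)$, only finitely many $x$ have bounded $\ell(x)$. For each of them the $p$-Kazhdan-Lusztig polynomials in the character formula of \cite{RW,AMRW} agree with the ordinary ones when $p$ is large. Hence
\begin{equation}\label{e:infinity}
b_N(p)\longrightarrow\infty\quad\text{as }p\to\infty .
\end{equation}
Call a subset of $\ZZ^r$ \emph{piecewise linear} if it is a finite Boolean combination of sets defined by linear inequalities with integer coefficients and by linear congruences to fixed moduli.

\begin{cor}\label{c:nonlinear}
We have $b_6(p)=O(p^{4/5})$. Moreover, there is no piecewise linear set $\Omega\subset\ZZ\times\ZZ^6$ such that, for all large primes $p$ and all $x$, the weight $\la(x)$ is exceptional exactly when $(p,x)\in\Omega$.
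\end{cor}
\begin{proof}
By Weil's bound for Kloosterman sums, the congruence $mm'\equiv1\pmod p$ has $Y^2/p+O(p^{1/2+o(1)})$ solutions with $3\leq m,m'\leq Y<p$ (see \cite{Sh}). Taking $Y=p^{4/5}$ in Theorem \ref{t:six} gives the bound.

Piecewise linear sets are the sets definable in Presburger arithmetic, and $\ell$ is a definable function. If $\Omega$ existed, $b_6$ would agree at large primes with a definable function of one variable. Such a function is eventually affine on each residue class to some modulus. On a class containing infinitely many primes, the bound forces its slope to be zero. This contradicts \eqref{e:infinity}.
\end{proof}

\section{Reducible characters in degree below $p^{1+\varepsilon}$}

We now look for zeros of \eqref{e:euler} modulo $p$ in which all $m_j$ are small and $k$ does not depend on $p$. Let $\Gamma=PSL_2(\FF_p)$, viewed as the subgroup of $PGL_2(\FF_p)$ of elements whose determinant is a square. For $\Sigma\subset\Gamma$ let $\Sigma^j$ be the set of products of $j$ elements of $\Sigma$. We use Helfgott's theorem in the form given by Pyber and Szab\'o.

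\begin{prop}[\cite{He,PS}]\label{p:growth}
There are absolute constants $c,\delta>0$ such that, for $p\geq5$, every generating set $\Sigma$ of $\Gamma$ satisfies $\Sigma^3=\Gamma$ or $|\Sigma^3|\geq c|\Sigma|^{1+\delta}$.
\end{prop}

\begin{lem}\label{l:fixed}
Let $p>31$ and let $v\in\Fp^{\,2}$ be nonzero. There are at most four $m\in\FF_p$ for which $v$ is an eigenvector of $R(m)^4$.
\end{lem}
\begin{proof}
Write $R(m)=mR_1+R_0$. Then
\[
R_1R_0-R_0R_1=\begin{pmatrix}0&-96\\96&0\end{pmatrix}
\]
is invertible, so $R_0$ and $R_1$ have no common eigenvector. Thus $\det(v,R(m)v)$ is a nonzero polynomial in $m$ of degree at most one. The trace and determinant of $R(m)$ are $\theta=34m-10$ and $\omega=144m^2+12m-48$. By the Cayley-Hamilton theorem,
\[
\det(v,R(m)^4v)=\theta(\theta^2-2\omega)\det(v,R(m)v).
\]
The cubic $\theta(\theta^2-2\omega)$ has leading coefficient $2^3\cdot7\cdot17\cdot31$. So the right side is a nonzero polynomial of degree at most four.
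\end{proof}

\begin{lem}\label{l:cover}
For every $\eta\in(0,1)$ there is an integer $k$ such that, for all large $p$, each element of $\Gamma$ is represented by a product $R(m_1)\cdots R(m_k)$ with $3\leq m_j\leq p^\eta$.
\end{lem}
\begin{proof}
Let $\Sigma\subset\Gamma$ consist of the classes of $R(m)^2$, where $3\leq m\leq p^\eta$ and $R(m)$ is invertible modulo $p$. There are at least $p^\eta-5$ such $m$. Every element of $\Gamma$ fixes a point of $\PP^1(\Fp)$, so by Lemma \ref{l:fixed} it arises from at most four of them. Hence $|\Sigma|\geq p^{\eta/2}$ for large $p$.

By Dickson's theorem \cite[II.8.27]{Hu}, a proper subgroup of $\Gamma$ of order greater than $60$ preserves a set of one or two points of $\PP^1(\Fp)$. If $\Sigma$ lay in such a subgroup, the squares of its elements would have a common fixed point, against Lemma \ref{l:fixed}. So $\Sigma$ generates $\Gamma$ for large $p$. The subgroup generated by $\Sigma^j$ consists of all products of elements of $\Sigma$ whose length is divisible by $j$. It is normal and nontrivial, so every $\Sigma^j$ also generates the simple group $\Gamma$.

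For large $p$, Proposition \ref{p:growth} now shows that each passage from $\Sigma^j$ to $\Sigma^{3j}$ either reaches $\Gamma$ or raises the cardinality at least to the power $1+\delta/2$. Choose $r$ with $(1+\delta/2)^r\eta/2>3$. Since $|\Gamma|<p^3$, we get $\Sigma^{3^r}=\Gamma$, and we may take $k=2\cdot3^r$.
\end{proof}

\begin{thm}\label{t:main}
For every $\varepsilon>0$ there is an integer $N$ such that the following holds for all sufficiently large primes $p$. There are $n<p^{1+\varepsilon}$ and partitions $\la,\nu\vdash n$ with at most $N$ rows such that
\begin{enumerate}
\item $h(\la)<p^{1+\varepsilon}$, and the tilting modules $T(\la)$ and $T_\zeta(\la)$ of rank $N$ have different characters;
\item the irreducible $H_n(\zeta)$-module $D^\nu_\zeta$ is reducible modulo $p$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume $\varepsilon<1$. Take $k$ from Lemma \ref{l:cover} with $\eta=\varepsilon/2$. Put $N=6k+6$ and $m_0=m_{k+1}=3$. The group $\Gamma$ is transitive on $\PP^1(\FF_p)$, so for large $p$ there are $m_1,\ldots,m_k$ between $3$ and $p^\eta$ with
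\[
\begin{pmatrix}4&2\end{pmatrix}R(m_1)\cdots R(m_k)\begin{pmatrix}2\\4\end{pmatrix}\equiv0\pmod p .
\]
By Theorem \ref{t:euler}, $p$ divides $E(\pi_{\mathbf m})$. If $p>N$, Proposition \ref{p:admissible} and Theorem \ref{t:criterion} show that $\la^\mu$ is exceptional for $\mu=\mu(\mathbf m)$.

Subtract the last entry $N-1$ from all entries of $\la^\mu$. This gives an exceptional partition $\la$, which is $p$-regular because $p>N$. By \eqref{e:weight} and \eqref{e:mu},
\[
\la_1\leq h(\la)\leq p\mu_1\leq p(k+2)(p^\eta+3).
\]
So both $h(\la)$ and $n=|\la|\leq N\la_1$ are less than $p^{1+\varepsilon}$ for large $p$. This proves (1), and (2) follows from Corollary \ref{c:reducible}.
\end{proof}

\begin{rem}
By \eqref{e:infinity}, the bound $p^{1+\varepsilon}$ cannot be replaced by $Cp$ for any constant $C$ in the principal block, and the translation principle gives the same for the other blocks. The proof above gives $N=O(\varepsilon^{-A})$ for an absolute constant $A$. We do not know whether for each fixed $N$ there is a $\gamma(N)>0$ such that $\ch T(\la)=\ch T_\zeta(\la)$ whenever $p$ is large and $h(\la)<p^{1+\gamma(N)}$. Theorem \ref{t:main} shows that such exponents must tend to $0$ as $N$ grows.
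\end{rem}

\end{document}
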